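\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{generic}{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\partn}[1]{{\smallskip \noindent \textbf{#1.}}}
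\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Temperature chaos in the Edwards--Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nearest-neighbor Edwards--Anderson spin glass with Gaussian couplings is chaotic in temperature, in every dimension $d \ge 2$ and at every pair of distinct temperatures, one of which may be zero.
This was predicted by Bray and Moore, and by Fisher and Huse.
As functions of the couplings, the correlations of a pair of spins at two temperatures become orthogonal faster than every power of the distance between the spins.
The overlap of configurations sampled at the two temperatures therefore tends to zero.
In a box of side $n$, a change of temperature of size $n^{-1/2+\varepsilon}$ is enough.
It follows that wherever there is spin-glass order, the Gibbs states diverge in mean square along every sequence of distinct temperatures.
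\end{abstract}

\maketitle

\section{Introduction}

A basic question about a system in equilibrium is how its Gibbs states respond to a small change of temperature.
Several examples show that the response can be erratic.
Van Enter and Ruszel~\cite{vER07} constructed lattice models whose Gibbs states have no limit at zero temperature, and Chazottes and Hochman~\cite{CH10} did so with finitely many spin values.
Coronel and Rivera-Letelier~\cite{CR19} found quadratic-like maps whose geometric Gibbs states diverge at a positive temperature.
In these examples the interaction or the map is designed for the purpose, and the divergence is located at one exceptional temperature.

The question comes from the theory of spin glasses, where sensitivity to temperature is expected to be the rule.
Bray and Moore~\cite{BM87} and Fisher and Huse~\cite{FH86,FH88} predicted that in the Edwards--Anderson model~\cite{EA75} every change of temperature, however small, randomizes the relative orientations of distant spins.
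This is known as \emph{temperature chaos}.
It is hard to observe~\cite{ABM02}, and simulations have been read as evidence both against it~\cite{BM00} and for it~\cite{KK07,FMPS13}.
Rigorous results have concerned mean-field models, directed polymers, or perturbations that add fresh randomness to the couplings, see~\S\ref{ss:notes}.

In this article we prove temperature chaos for the Edwards--Anderson model itself, with nearest-neighbor Gaussian couplings.

To state our results, fix an integer $d \ge 2$ and let $V_n$ be either the torus $(\Z/n\Z)^d$ or a cube of side $n$ in $\Z^d$.
Distances are measured in the supremum norm $|\cdot|$.
To each nearest-neighbor edge $e = xy$ attach an independent standard Gaussian \emph{coupling} $J_e$, and for $\sigma$ in $\{-1,1\}^{V_n}$ put
\[
\sigma_e \coloneqq \sigma_x \sigma_y
\quad \text{and} \quad
H(\sigma) \coloneqq - \sum_e J_e \sigma_e .
\]
For the cube, the boundary condition is either free, or given by fixed spins outside $V_n$ that do not depend on the couplings.
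For $\beta$ in $(0,+\infty)$, denote by $\av{\cdot}_\beta$ the average for the probability measure proportional to $\exp(-\beta H)$.
For $\beta = +\infty$ we use the uniform measure on the minimizers of $H$.
The expectation in the couplings is denoted by $\E$.
The \emph{overlap} of two configurations is
\[
\cR \coloneqq n^{-d} \sum_{x \in V_n} \sigma_x \sigma'_x .
\]
We write $\av{\cdot}_{\beta,\beta'}$ for the average when $\sigma$ and $\sigma'$ are sampled independently at $\beta$ and at $\beta'$, with the same couplings.

Our main results are Theorems~\ref{t:orthogonality} and~\ref{t:cell} in~\S\ref{s:main results}.
The next three statements follow from the first of them.

\begin{generic}[Temperature Chaos]
Let $d \ge 2$ and $0 < \beta < \beta' \le +\infty$.
There are positive constants $C$ and $c$ such that the following properties hold for every $n \ge 3$.
\begin{enumerate}
\item[1.]
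On the torus, for all distinct $x$ and $y$ we have
\begin{multline*}
\left| \E \left[ \av{\sigma_x\sigma_y}_\beta \av{\sigma_x\sigma_y}_{\beta'} \right] \right|
\\ \le
C \exp\left( - e^{c \sqrt{\log |x-y|}} \right)
\left( \E \av{\sigma_x\sigma_y}_\beta^2 \right)^{1/2}
\left( \E \av{\sigma_x\sigma_y}_{\beta'}^2 \right)^{1/2}.
\end{multline*}
Moreover, for all odd continuous functions $g$ and $g'$ on $[-1,1]$, the expectation of $g(\av{\sigma_x\sigma_y}_\beta) \, g'(\av{\sigma_x\sigma_y}_{\beta'})$ tends to $0$ as $|x-y| \to +\infty$, uniformly in $n$.
\item[2.]
We have $\E \av{\cR^2}_{\beta,\beta'} \le C n^{-d}$ on the torus, and $\E \av{\cR^2}_{\beta,\beta'} \le C n^{-2}$ on the cube.
\end{enumerate}
\end{generic}

Part~2 is temperature chaos in its usual sense.
On the torus, it says that the overlap is as small as that of two independent sequences of coin tosses.
The model is believed to have a spin-glass phase for $d \ge 3$, in which $\E\av{\cR^2}_{\beta,\beta}$ stays away from $0$, but the existence of this phase is an open problem, see~\cite{Pei26}.
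We neither prove it nor use it.
Part~1 bounds a correlation \emph{coefficient}, so it has content whether or not the correlations themselves decay.

The two temperatures can be allowed to merge as the system grows.

\begin{generic}[Chaos Length]
Let $\varepsilon > 0$, and let $(\beta_n)$ and $(\beta_n')$ be sequences in a compact subset of $(0,+\infty)$ satisfying $\beta_n' - \beta_n \ge n^{-1/2+\varepsilon}$.
Then $\E \av{\cR^2}_{\beta_n,\beta_n'} \to 0$ as $n \to +\infty$, both on the torus and on the cube.
\end{generic}

Scaling theory predicts that chaos sets in at a length of order $|\beta-\beta'|^{-1/\zeta}$, for some exponent $\zeta > 0$.
In these terms we prove $\zeta \ge 1/2$.
Simulations in dimension~$3$ give a value close to $1$~\cite{KK07}.

We now pass to infinite volume.
Put $\Lambda_k \coloneqq \{-k,\dots,k\}^d$, and for probability measures $\mu$ and $\mu'$ on $\{-1,1\}^{\Z^d}$ put
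\begin{align*}
q(\mu) & \coloneqq \limsup_{k \to +\infty} \frac{1}{|\Lambda_k|^{2}} \sum_{x,y \in \Lambda_k} \mu(\sigma_x\sigma_y)^2,
\\
\dist(\mu,\mu')^2 & \coloneqq \limsup_{k \to +\infty} \frac{1}{|\Lambda_k|^{2}} \sum_{x,y \in \Lambda_k} \left( \mu(\sigma_x\sigma_y) - \mu'(\sigma_x\sigma_y) \right)^2 .
\end{align*}
The state $\mu$ has \emph{spin-glass order} if $q(\mu) > 0$.
Given inverse temperatures $(\beta_i)_{i \ge 1}$, consider the couplings $J$ on $\Z^d$ together with the Gibbs measures on $\Lambda_n$ at all the $\beta_i$, with free or fixed boundary conditions.
By compactness, these converge jointly in law along a subsequence of $n$.
We call a limit $(J,(\mu_i)_{i \ge 1})$ a \emph{joint metastate}, after~\cite{AW90,NS97}.

\begin{generic}[Sensitive Dependence at Every Temperature]
For every sequence $(\beta_i)_{i \ge 1}$ of distinct elements of $(0,+\infty]$ and every joint metastate, we have almost surely
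\[
\dist(\mu_i,\mu_{i'})^2 \ge \max\{ q(\mu_i), q(\mu_{i'}) \}
\quad \text{for all } i \ne i'.
\]
In particular, a subsequence of $(\mu_i)_{i \ge 1}$ can converge for $\dist$ only if $q(\mu_i)$ tends to $0$ along it.
\end{generic}

In~\cite{CR19} the map is chosen after the sequence of temperatures.
Here one model serves for every sequence.
The notion of convergence is different, though: $\dist$ sees correlations at large distances, and we make no claim about weak* convergence.

The difficulty in the proof is that a change of temperature multiplies all couplings by the same factor, and brings no new randomness.
Our starting point is that two couplings $a$ and $b$ in series act through the product $\tanh(\beta a)\tanh(\beta b)$, whose level curves depend on $\beta$.
Two couplings are in series only if all the other couplings at their common vertex vanish, and this has probability zero.
We overcome this in three steps.
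First, a correlation is analytic in each coupling, so integral operators of moderate norm recover its values on this null set.
Second, call a vertex \emph{vacant} if all its couplings vanish.
The response to a pair of couplings in series through a vacant vertex determines, by a linear formula, the dependence on the couplings around it.
This allows us to move the vacancy through the lattice.
Third, every large cube is likely to contain a nearly vacant vertex.
Together, these facts show that in each large cube the correlations at the two temperatures make a small but definite angle.
By gauge symmetry many cubes are involved, and the cosines multiply.

\subsection{Organization}
In~\S\ref{s:preliminaries} we introduce the class of functions to which our estimates apply.
In~\S\ref{s:main results} we state Theorems~\ref{t:orthogonality} and~\ref{t:cell}, and deduce the three statements above.
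The theorems are proved in~\S\ref{s:proofs}.
Two ingredients that do not involve spin systems are left for the end: an identity for polynomials in Appendix~\ref{s:series}, which is where the difference of temperatures enters, and a lemma on products of projections in Appendix~\ref{s:projections}.

\subsection{Notes and references}
\label{ss:notes}
The closest earlier result is Chatterjee's theorem on \emph{disorder} chaos for the ground state of the Edwards--Anderson model~\cite{Cha23}, extended to all temperatures by Chen, Kim, and Sen~\cite{CKS24}.
There the couplings are perturbed by independent noise.
We borrow from these papers the observation that every term in the spectral expansion of a correlation contains a long path, see Lemma~\ref{l:gauge}.

For mean-field spin glasses, temperature chaos was proved by Panchenko for generic even mixtures~\cite{Pan16}, and by Aronow and Lopatto for the Sherrington--Kirkpatrick model~\cite{AL26}.
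It fails for pure spherical models~\cite{Sub17}.
Ganguly, Ginsburg, and Himwich proved that the free energies of the continuum directed polymer decouple at widely separated low temperatures~\cite{GGH26}.
For the Edwards--Anderson model, a conditional argument relating temperature chaos to reentrance of a phase boundary is given in~\cite{NOO25}.

The idea that summing over some spins turns a change of temperature into a change of the effective couplings underlies the real-space renormalization studies of chaos, see for example~\cite{MBK82,ABM02}.
The motion of a vacancy in~\S\ref{ss:vacancy} is reminiscent of the path arguments for kinetically constrained dynamics with a mobile cluster~\cite{BT04}.

Our proof uses that the couplings can be arbitrarily small and arbitrarily large, so it does not apply to couplings equal to $\pm 1$.
We do not obtain the exponential decay in $|x-y|$ that scaling theory predicts.

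\section{Preliminaries}
\label{s:preliminaries}

In this section we define observables, study how they depend on a few couplings, and construct operators that evaluate them at prescribed couplings.

We fix $d \ge 2$, numbers $0 < \beta_0 < \beta_1 < +\infty$, and odd positive integers $j$ and $j'$.
Unless otherwise stated, $C$ and $c$ denote positive constants that depend only on these data and that may change from line to line.
What we prove for $j$ in this section also holds for $j'$.

\subsection{Observables}
For an integer $L \ge 1$, let $E_L$ be the set of edges of $\Z^d$ with an endpoint in $\Lambda_{L-1}$.
Let $\bP$ be the standard Gaussian measure on $\R^{E_L}$.
Put $\cH \coloneqq L^2(\bP)$, and denote its norm by $\|\cdot\|$.

For a subset $U$ of $E_L$, we write $J_U$ for the restriction of $J$ to $U$, and $\E_U$ for the integral in the couplings of $U$ alone.
For $p$ in $\R^U$, we denote by $J[p]$ the result of replacing $J_U$ by $p$.
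An operator on $\cH$ \emph{acts on $U$} if it is the tensor product of a bounded operator in the variables $J_U$ with the identity in the other variables.
Operators acting on disjoint sets commute.

\begin{defi}
\label{d:observable}
Let $V$ be a finite set containing $\Lambda_L$.
Let $H_0$ and $h$ be real functions on $\{-1,1\}^V$ that do not depend on the spins in $\Lambda_{L-1}$, with $|h| \le 1$.
For $\beta$ in $(0,+\infty]$, denote by $\av{\cdot}_{\beta,J}$ the Gibbs average for the Hamiltonian
\[
H_0(\sigma) - \sum_{e \in E_L} J_e \sigma_e .
\]
A \emph{$\beta$-observable} is a function on $\R^{E_L}$ of the form $f(J) = \av{\sigma_0 h}_{\beta,J}$.
\end{defi}

\subsection{Gauge symmetry}
For $e$ in $E_L$, let $s_e$ be the orthogonal projection of $\cH$ onto the functions that are odd in $J_e$.
These projections commute with each other, and with multiplication by every function of $(|J_e|)_{e \in E_L}$.
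For a subset $X$ of $E_L$, put
\[
s_X \coloneqq \prod_{e \in X} s_e \prod_{e \notin X} (1 - s_e).
\]
The projections $s_X$ are mutually orthogonal, and their sum is the identity.
The next lemma is a version of the key observation of~\cite{Cha23}.

\begin{lemm}
\label{l:gauge}
Let $f$ be a $\beta$-observable.
If $s_X f^j \ne 0$, then $X$ contains a path from $0$ to a vertex outside $\Lambda_{L-1}$.
\end{lemm}

\begin{proof}
Let $v$ be in $\Lambda_{L-1}$, and reverse the signs of all the couplings at $v$.
The change of variable $\sigma_v \mapsto -\sigma_v$ shows that $f^j$ changes sign if $v = 0$, and is unchanged otherwise.
The same is then true of $s_X f^j$.
But $s_X f^j$ changes sign precisely when $v$ has odd degree in $X$.
So $0$ is the only vertex of $\Lambda_{L-1}$ with odd degree in $X$.
Its connected component in $X$ must contain a second vertex of odd degree.
\end{proof}

\subsection{Dependence on a few couplings}
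A subset $U$ of $E_L$ is \emph{small} if it has at most $d \, 4^d$ elements.
Let $\beta$ be in $[\beta_0,\beta_1]$, let $f$ be a $\beta$-observable, and let $U$ be small.
Denote by $\av{\cdot}^U$ the Gibbs average when the couplings of $U$ are set to $0$.
For $X \subset U$ put
\[
a_X \coloneqq \Bigl\langle \sigma_0 h \prod_{e \in X} \sigma_e \Bigr\rangle^U,
\quad \text{and} \quad
\Upsilon_U \coloneqq \max_{X \subset U} |a_X| .
\]
These numbers do not depend on $J_U$.
With $u_e \coloneqq \tanh(\beta J_e)$, we have
\begin{equation}
\label{e:local form}
f(J)
=
\frac{\av{\sigma_0 h \exp(\beta \sum_{e \in U} J_e \sigma_e)}^U}{\av{\exp(\beta \sum_{e \in U} J_e \sigma_e)}^U}
=
\frac{\sum_{X \subset U} a_X \prod_{e \in X} u_e}{\av{\prod_{e \in U} (1 + u_e \sigma_e)}^U}.
\end{equation}

\begin{lemm}
\label{l:local}
The following properties hold.
\begin{enumerate}
\item[1.]
Let all the coordinates of $p$ be real, except for one whose imaginary part is at most $\pi/(4\beta_1)$ in absolute value.
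Then $f(J[p])$ is holomorphic in that coordinate, and
\[
|f(J[p])| \le C \exp\Bigl( C \sum_{e \in U} |\operatorname{Re} p_e| \Bigr) \Upsilon_U .
\]
\item[2.]
We have $c \Upsilon_U^{2j} \le \E_U f^{2j} \le C \Upsilon_U^{2j}$.
In particular, $\|\Upsilon_U^j\| \le C \|f^j\|$.
\item[3.]
For every edge $e$ and every $T > 0$ we have
\[
\E_{\{e\}} \bigl[ f^{2j} \one_{|J_e| > T} \bigr] \le C e^{-T^2/4} \, \E_{\{e\}} f^{2j}.
\]
\item[4.]
Let $v \ne 0$ be such that $v + \Lambda_1 \subset \Lambda_{L-1}$, and let $U$ be the set of edges with both endpoints in $v + \Lambda_1$.
Given $\theta > 0$, let $W$ be the event that $|J_e| \le \theta$ for every edge $e$ at $v$.
Then
\[
\E_U \bigl[ f^{2j} \one_W \bigr] \ge c \, \bP(W) \, \E_U f^{2j}.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
\partn{1}
Put $\Sigma \coloneqq \sum_{e \in U} |\operatorname{Re} p_e|$, and use the first quotient in~\eqref{e:local form}.
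Expanding $\exp(\beta p_e \sigma_e) = \cosh(\beta p_e) + \sigma_e \sinh(\beta p_e)$ bounds the numerator by $2^{|U|} e^{\beta \Sigma} \Upsilon_U$.
The real part of the denominator is at least $e^{-\beta\Sigma} \cos(\pi/4)$.

\partn{2}
The upper bound follows from part~1.
For the lower bound, use the second quotient in~\eqref{e:local form}, whose denominator is in $(0,2^{|U|}]$.
The $u_e$ are independent and symmetric, so the monomials in the numerator are orthogonal.
Hence
\begin{equation}
\label{e:orthogonal monomials}
\E_U f^2 \ge 4^{-|U|} \sum_{X \subset U} a_X^2 \prod_{e \in X} \E u_e^2 \ge c \Upsilon_U^2 ,
\end{equation}
and we conclude by Jensen's inequality.

\partn{3}
Apply parts~1 and~2 with $U = \{e\}$, and note that the expectation of $e^{C|J_e|} \one_{|J_e| > T}$ is at most a constant times $e^{-T^2/4}$.

\partn{4}
Under $\av{\cdot}^U$ the spin $\sigma_v$ is symmetric and independent of the others.
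So $a_X = 0$ if $v$ has odd degree in $X$.
Otherwise, the vertices of odd degree in $X$ form a subset of even cardinality of $(v+\Lambda_1) \setminus \{v\}$.
Since $d \ge 2$, this punctured cube is connected.
Thus there is $X' \subset U$ with no edge at $v$ and with the same vertices of odd degree as $X$, and we have $a_{X'} = a_X$.
This shows that $\Upsilon_U$ is the maximum of $|a_X|$ over the sets $X$ with no edge at $v$.

Conditioned on $W$, the $u_e$ are still independent and symmetric, and the law of those with $e$ not at $v$ is unchanged.
So the argument for~\eqref{e:orthogonal monomials} gives $\E_U[f^{2j} \mid W] \ge c \Upsilon_U^{2j}$.
Now apply the upper bound in part~2.
\end{proof}

\subsection{Evaluation operators}
\label{ss:evaluation}
Fix an integer $D \ge 3$, and put
\[
r \coloneqq \min \left\{ \frac{1}{8\beta_1}, \frac{1}{4d} \right\}.
\]
We use Markov's inequality for polynomials~\cite[Theorem~5.1.8]{BE95}: a polynomial $Q$ of degree at most $n$ satisfies $\max_{[-1,1]}|Q'| \le n^2 \max_{[-1,1]}|Q|$.

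\begin{lemm}
\label{l:kernel}
There is a function $\phi \colon \R \to \R$ supported on $[-r,r]$, such that $\int Q \phi = Q(0)$ for every polynomial $Q$ of degree at most $D$, and such that both $\sup |\phi|$ and the Lipschitz constant of $\phi$ are at most $D^C$.
\end{lemm}

\begin{proof}
Denote by $P_i$ the Legendre polynomials.
Let $\phi_0$ be equal to
\[
\frac{1}{r} \sum_{i=0}^D (2i+1) P_i(0) P_i(2t/r)
\]
on $[-r/2,r/2]$, and to $0$ elsewhere.
By orthogonality, $\int Q \phi_0 = Q(0)$ if $Q$ has degree at most $D$.
Since $|P_i| \le 1$ on $[-1,1]$, Markov's inequality shows that the supremum and the total variation of $\phi_0$ are at most $D^C$.
The convolution $\phi \coloneqq \phi_0 * \phi_0$ has the required properties.
\end{proof}

Let $U$ be small, let $T \ge 1$, and let $p \colon \R^U \to [-T,T]^U$ be measurable.
We abbreviate $J[p(J_U)]$ to $J[p]$, and define an operator acting on $U$ by
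\[
(\ell_p \psi)(J) \coloneqq \int_{\R^U} \psi\bigl( J[p(J_U) + t] \bigr) \prod_{e \in U} \phi(t_e) \dd t .
\]
We write $\ell_0$ when $p$ is identically $0$.

\begin{lemm}
\label{l:evaluation}
The following properties hold.
\begin{enumerate}
\item[1.]
$\|\ell_p\| \le D^C e^{CT^2}$.
\item[2.]
If $\beta$ is in $[\beta_0,\beta_1]$ and $f$ is a $\beta$-observable, then the function $J \mapsto (\ell_p f^j)(J) - f(J[p])^j$ has norm at most $D^C e^{CT} 4^{-D} \|f^j\|$.
\item[3.]
If $T = 1$, then every $\psi$ in $\cH$ satisfies
\[
|\ell_p \psi - \ell_0 \psi| \le D^C \, |p(J_U)| \, (\E_U \psi^2)^{1/2}.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
For fixed $J$, the number $(\ell_p\psi)(J)$ is the Lebesgue integral of $\psi(J[t])$ against $\prod_e \phi(t_e - p_e(J_U))$.
This kernel is bounded by $D^C$, and on its support the Gaussian density is at least $e^{-CT^2}$.
The Cauchy--Schwarz inequality gives $|\ell_p \psi| \le D^C e^{CT^2} (\E_U\psi^2)^{1/2}$, and part~1 follows.
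Part~3 is proved in the same way, because the kernels of $\ell_p$ and $\ell_0$ differ by at most $D^C|p(J_U)|$.

For part~2, consider $f(J[p+t])^j$ as a function of one coordinate $t_e$, with the others fixed in $[-r,r]$.
By part~1 of Lemma~\ref{l:local}, on the disk $|t_e| \le 4r$ it is holomorphic and bounded by $e^{CT}\Upsilon_U^j$.
So on $[-r,r]$ it is within $e^{CT}4^{-D}\Upsilon_U^j$ of its Taylor polynomial of degree $D$.
Its integral against $\phi$ is thus within $D^C e^{CT}4^{-D}\Upsilon_U^j$ of its value at $t_e = 0$.
Apply this to one coordinate after another, and then use part~2 of Lemma~\ref{l:local}.
\end{proof}

\section{Main results}
\label{s:main results}

In~\S\ref{ss:statements} we state Theorem~\ref{t:orthogonality}, on the orthogonality of observables, and Theorem~\ref{t:cell}, the local statement behind it.
In~\S\ref{ss:consequences} we assume Theorem~\ref{t:orthogonality} and prove the statements in the introduction.

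\subsection{Statements of main results}
\label{ss:statements}
In both theorems, $\beta$ is in $[\beta_0,\beta_1]$ and $\beta'$ is in $(\beta,\beta_1] \cup \{+\infty\}$.
We let $f$ be a $\beta$-observable and $f'$ a $\beta'$-observable on $\R^{E_L}$.
They need not be defined by the same $V$, $H_0$, and $h$.
Put
\[
F \coloneqq f^j,
\quad
F' \coloneqq (f')^{j'},
\quad \text{and} \quad
\Delta \coloneqq \min\{1, \beta' - \beta\}.
\]

\begin{theoalph}[Orthogonality]
\label{t:orthogonality}
For every $\varepsilon$ in $(0,1/2)$ there are positive constants $C$ and $c$, depending only on $\varepsilon$, $d$, $\beta_0$, $\beta_1$, $j$, and $j'$, such that if $\Delta \ge L^{-1/2+\varepsilon}$, then
\[
|\E [F F']| \le C \exp\left( - e^{c \sqrt{\log L}} \right) \|F\| \, \|F'\| .
\]
\end{theoalph}

Given an integer $R \ge 3$ and $z$ in $\Z^d$, the \emph{cell} of $z$ is
\[
Q_z \coloneqq Rz + \{0,\dots,R-1\}^d .
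\]
Let $E(z)$ be the set of edges with an endpoint in $Q_z$, and let $\hE(z)$ be the set of edges with both endpoints in $Q_z + \Lambda_1$.
Then $E(z) \subset \hE(z)$, and $\hE(z)$ is disjoint from $\hE(z')$ whenever $|z-z'| \ge 2$.

The next theorem splits a projection associated with a cell into a part that nearly annihilates $F$, a part that nearly annihilates $F'$, and a small remainder.

\begin{theoalph}[Separation in one cell]
\label{t:cell}
For every $\delta$ in $(0,1)$ there are constants $D_0$ and $C$, depending only on $\delta$, $d$, $\beta_0$, $\beta_1$, $j$, and $j'$, such that for every integer $D \ge D_0$ there is an integer $R$ in $[3,D^C]$ with the following property.
Put
\[
M \coloneqq \Delta^{-1} \exp\left( C (\log D)^2 \right),
\]
and let $z \ne 0$ be such that $Q_z + \Lambda_1 \subset \Lambda_{L-1}$.
Then there is a function $\chi_z$ of $(|J_e|)_{e \in \hE(z)}$, with values in $\{0,1\}$, such that:
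\begin{enumerate}
\item[1.]
$\E_{\hE(z)} [(1-\chi_z) F^2] \le \delta \, \E_{\hE(z)} F^2$.
\item[2.]
For the orthogonal projection
\[
G_z \coloneqq \chi_z \cdot \Bigl( 1 - \prod_{e \in E(z)} (1 - s_e) \Bigr),
\]
there are operators $A_z$ and $A_z'$ acting on $\hE(z)$ that satisfy
\begin{gather*}
\|G_z - A_z - A_z'\| \le \delta,
\qquad
\|A_z'\| \le M,
\\
\|A_z F\| \le M 4^{-D} \|F\|,
\qquad
\|A_z' F'\| \le M 4^{-D} \|F'\| .
\end{gather*}
\end{enumerate}
\end{theoalph}

\subsection{Proof of the statements in the introduction assuming Theorem~\ref{t:orthogonality}}
\label{ss:consequences}
Let $x$ and $y$ be in $V_n$.
On the torus, put $L(x,y) \coloneqq \max\{0,|x-y| - 1\}$.
On the cube, let $b(x)$ be the largest integer such that $x + \Lambda_{b(x)} \subset V_n$, and put
\[
L(x,y) \coloneqq \min\bigl\{ |x-y|, \max\{b(x),b(y)\} \bigr\}.
\]
Suppose $L \coloneqq L(x,y) \ge 1$.
Exchanging $x$ and $y$ if necessary, $x + \Lambda_L$ is embedded in $V_n$, and $y$ is not in $x + \Lambda_{L-1}$.
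Condition on the couplings outside $x + E_L$.
Then $\av{\sigma_x\sigma_y}_\beta$ is a translate of a $\beta$-observable, with $h = \sigma_y$, and similarly for $\beta'$.
Apply Theorem~\ref{t:orthogonality}, and then the Cauchy--Schwarz inequality in the remaining couplings.
Writing $\xi(L) \coloneqq \exp(-e^{c\sqrt{\log L}})$, we find that if $\Delta \ge L^{-1/2+\varepsilon}$, then
\begin{equation}
\label{e:two point}
\left| \E \left[ \av{\sigma_x\sigma_y}_\beta^j \av{\sigma_x\sigma_y}_{\beta'}^{j'} \right] \right|
\le
C \xi(L) \left( \E \av{\sigma_x\sigma_y}_\beta^{2j} \right)^{1/2} \left( \E \av{\sigma_x\sigma_y}_{\beta'}^{2j'} \right)^{1/2}.
\end{equation}
Put $\xi(0) \coloneqq 1$, and note that $\xi$ decreases faster than every power.

\partn{1}
We prove Temperature Chaos.
For fixed $\beta < \beta'$, inequality~\eqref{e:two point} holds for all large $L$, and hence for all $L \ge 0$ after increasing $C$.
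The case $j = j' = 1$ gives the first assertion of part~1.
The second follows from the general case, because odd polynomials are dense among odd continuous functions.
For part~2 we use
\begin{equation}
\label{e:overlap}
\E \av{\cR^2}_{\beta,\beta'} = n^{-2d} \sum_{x,y \in V_n} \E \left[ \av{\sigma_x\sigma_y}_\beta \av{\sigma_x\sigma_y}_{\beta'} \right].
\end{equation}
On the torus, the sum is at most $C n^d$.
On the cube,
\[
\xi(L(x,y)) \le \xi(|x-y|) + \xi(b(x))^{1/2} \xi(b(y))^{1/2},
\]
and each value of $b$ is taken at most $2dn^{d-1}$ times.
So the sum is at most $C(n^d + n^{2d-2})$.

\partn{2}
To prove the statement on the Chaos Length, we may assume $\varepsilon < 1/2$.
If $L(x,y) \ge n^{1-\varepsilon}$, then $L(x,y)^{-1/2+\varepsilon/2} \le n^{-1/2+\varepsilon}$, so~\eqref{e:two point} applies with $\varepsilon/2$ in place of $\varepsilon$.
The remaining pairs form a vanishing proportion of the terms in~\eqref{e:overlap}.

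\partn{3}
To prove the Sensitive Dependence at Every Temperature, fix $i \ne i'$ and put
\[
Y_k \coloneqq \frac{1}{|\Lambda_k|^2} \sum_{x,y \in \Lambda_k} \mu_i(\sigma_x\sigma_y) \mu_{i'}(\sigma_x\sigma_y).
\]
This is the average of a squared overlap, so $Y_k \ge 0$.
For fixed $x$ and $y$ and large $n$ we have $L(x,y) = |x-y|$.
Passing to the limit in~\eqref{e:two point}, we obtain $\E Y_k \le C/|\Lambda_k|$, with $C$ depending on $\beta_i$ and $\beta_{i'}$.
This is summable in $k$, so $Y_k \to 0$ almost surely.
Expanding the square in the definition of $\dist$ gives the desired inequality.
\qed

\section{Proof of main results}
\label{s:proofs}

We keep the notation of~\S\ref{ss:statements}.
In~\S\ref{ss:vacancy} we show how to move a vacancy by one step.
We prove Theorem~\ref{t:cell} in~\S\ref{ss:proof of cell}, and Theorem~\ref{t:orthogonality} in~\S\ref{ss:proof of orthogonality}.

Fix an integer $D \ge 3$, and put $T \coloneqq \log D$.
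For a vertex $v$, let $J^v$ be obtained from $J$ by setting all the couplings at $v$ to $0$, and put $F^v(J) \coloneqq F(J^v)$.

\begin{defi}
A function $\psi$ in $\cH$ is \emph{recoverable from $U$ at cost $M$} if there is an operator $B$ acting on $U$ such that
\[
\|B\| \le M,
\quad
\|BF - \psi\| \le M 4^{-D} \|F\|,
\quad \text{and} \quad
\|BF'\| \le M 4^{-D} \|F'\| .
\]
\end{defi}

A sum or difference of recoverable functions is recoverable, and the costs add.
Enlarging $U$, or applying to $\psi$ an operator of norm at most $1$ acting on $U$, does not increase the cost.

\subsection{Moving a vacancy}
\label{ss:vacancy}

\begin{lemm}
\label{l:vacancy}
Let $v$ and $x$ be neighbors, both different from $0$, such that $\{v,x\} + \Lambda_1 \subset \Lambda_{L-1}$.
Let $U$ be the set of edges with both endpoints in $\{v,x\} + \Lambda_1$, and let $\chi_U$ be the indicator of the event that $|J_e| \le T$ for all $e$ in $U$.
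Then $\chi_U \cdot (F^v - F^x)$ is recoverable from $U$ at cost
\[
M_0 \coloneqq \Delta^{-1} \exp\left( C (\log D)^2 \right).
\]
\end{lemm}

\begin{proof}
The set $U$ is small.
We work on the event $\chi_U = 1$, and all maps $p$ below are extended by $0$ outside it.
Call $K = J[p]$ \emph{admissible} if $p$ is a measurable function of $J_U$, and if
\[
K_e = 0 \text{ for $e$ at $v$},
\quad
|K_e| \le T \text{ for $e$ at $x$},
\quad \text{and} \quad
|K_e| \le 2T \text{ for $e$ in $U$}.
\]
In part~1 we approximate by a polynomial the response of $F$ to two couplings in series through $v$.
In part~2 we recover the effect of making these couplings infinite.
In part~3 we use this to erase the couplings at $x$.

\partn{1}
Let $K$ be admissible, and let $x' \ne x$ be a neighbor of $v$.
Denote by $K(a,b)$ the result of giving the edges $vx$ and $vx'$ the couplings $a$ and $b$, and put
\[
\omega(a,b) \coloneqq \tanh(\beta a) \tanh(\beta b).
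\]
We have
\begin{equation}
\label{e:series}
\sum_{\sigma_v = \pm 1} e^{\beta \sigma_v (a \sigma_x + b \sigma_{x'})}
=
2 \cosh(\beta a) \cosh(\beta b) \bigl( 1 + \omega(a,b) \sigma_x \sigma_{x'} \bigr).
\end{equation}
None of $H_0$, $h$, and $\sigma_0$ depends on $\sigma_v$.
Hence $f(K(a,b)) = g_K(\omega(a,b))$, where
\[
g_K(u) \coloneqq \frac{f(K) + \alpha u}{1 + \kappa u},
\quad
\alpha \coloneqq \av{\sigma_0 h \sigma_x \sigma_{x'}}_{\beta,K},
\quad \text{and} \quad
\kappa \coloneqq \av{\sigma_x\sigma_{x'}}_{\beta,K}.
\]
Conditioning on all the spins other than $\sigma_x$ gives
\[
|\kappa| \le \tanh(2d\beta T) \le 1 - D^{-C}.
\]
By part~1 of Lemma~\ref{l:local}, both $|f(K)|$ and $|f(K(1,1))|$ are at most $D^C \Upsilon_U$.
Solving $f(K(1,1)) = g_K(\tanh^2 \beta)$ for $\alpha$, we get $|\alpha| \le D^C \Upsilon_U$.
Thus $|g_K| \le D^C\Upsilon_U$ on $[-1,1]$.

Expand $(1+\kappa u)^{-1}$ as a geometric series, and truncate it after $D^{C}$ terms, for a large enough integer $C$.
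This gives a polynomial within $D^C 4^{-D} \Upsilon_U$ of $g_K$ on $[-1,1]$.
Taking $j$-th powers, we find a polynomial $Q_K$ such that
\begin{equation}
\label{e:polynomial approximation}
\max_{[-1,1]} |g_K^j - Q_K| \le D^C 4^{-D} \Upsilon_U^j .
\end{equation}
Its degree is at most an integer $n \le D^C$ that does not depend on $K$ or $J$.

\partn{2}
We claim that for $\varsigma$ in $\{-1,1\}$ the function
\begin{equation}
\label{e:wire}
\chi_U \cdot \bigl( g_K(\varsigma)^j - F(K) \bigr)
\end{equation}
is recoverable from $U$ at cost $M_0$.

Let $(c_i,p_i,q_i)_i$ be given by Lemma~\ref{l:series} for $n$ and $\varsigma$.
The points $p_i$ and $q_i$ of $\R^2$ have coordinates at most $C \log D$ in absolute value, and $\sum_i |c_i| \le D^C/\Delta$.
Identify $K(p_i)$ and $K(q_i)$ with their restrictions to $U$, which are functions of $J_U$, and put
\[
B \coloneqq \chi_U \sum_i c_i \left( \ell_{K(p_i)} - \ell_{K(q_i)} \right).
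\]
By part~1 of Lemma~\ref{l:evaluation}, we have $\|B\| \le M_0$.

Apply Lemma~\ref{l:series} to $Q_K$, and use~\eqref{e:polynomial approximation} and $g_K(0)^j = F(K)$.
We obtain
\[
\Bigl| g_K(\varsigma)^j - F(K) - \sum_i c_i \bigl( F(K(p_i)) - F(K(q_i)) \bigr) \Bigr|
\le
\Delta^{-1} D^C 4^{-D} \Upsilon_U^j .
\]
By part~2 of Lemma~\ref{l:local} and part~2 of Lemma~\ref{l:evaluation}, the function $BF$ is therefore within $M_0 4^{-D}\|F\|$ of~\eqref{e:wire}.

It remains to bound $BF'$.
The points $p_i$ and $q_i$ are $\beta'$-equivalent, in the sense of Appendix~\ref{s:series}.
If $\beta'$ is finite, then~\eqref{e:series} with $\beta'$ in place of $\beta$ shows that $F'(K(p_i)) = F'(K(q_i))$.
So $\|BF'\| \le M_0 4^{-D} \|F'\|$, by part~2 of Lemma~\ref{l:evaluation}.

If $\beta' = +\infty$, then $p_i = (a,b)$ and $q_i = (a,b')$, with $b, b' \ge |a| + 1$.
Consider the integrals that define $\ell_{K(p_i)}F'$ and $\ell_{K(q_i)}F'$.
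In both of them the coupling of $vx'$ is at least $|a| + 1 - r$.
The absolute values of the other couplings at $v$ add up to at most $|a| + (2d-1)r$, which is smaller.
So every ground state has $\sigma_v = \sigma_{x'}$, and in this range the set of ground states does not depend on the coupling of $vx'$.
The two integrands coincide, and $BF' = 0$.
This proves the claim.

\partn{3}
Let $\tau$ be one of the $2(d-1)$ unit vectors of $\Z^d$ orthogonal to $x - v$, and put
\[
x' \coloneqq v + \tau
\quad \text{and} \quad
y \coloneqq x + \tau .
\]
The vertices $v$, $x$, $y$, $x'$ form a square.
The number $g_K(\varsigma)$ is the Gibbs average of $\sigma_0 h$, for the couplings $K$, conditioned on $\sigma_{x'} = \varsigma \sigma_x$.
So it depends on $K_{xy}$ and $K_{x'y}$ only through $K_{xy} + \varsigma K_{x'y}$.
Suppose that $K$ and $\tK$ are admissible, differ only on these two edges, and give the same value to this combination.
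Then
\[
F(K) - F(\tK) = \bigl( g_{\tK}(\varsigma)^j - F(\tK) \bigr) - \bigl( g_K(\varsigma)^j - F(K) \bigr),
\]
so $\chi_U \cdot (F(K) - F(\tK))$ is recoverable from $U$ at cost $2M_0$, by part~2.

Start from $K = J^v$, and change the pair $(K_{xy},K_{x'y}) = (s,s')$ in two steps:
\[
(s,s') \longrightarrow (s/2, \, s' + s/2) \longrightarrow (0,s').
\]
The first step preserves the sum, and the second preserves the difference.
So both are of the type just considered, and together they erase the coupling of $xy$ and change nothing else.
Do this for each $\tau$ in turn.
All the configurations that appear are admissible.

At the end, the only edge at $x$ that can have a nonzero coupling is the one opposite to $vx$.
Summing over $\sigma_x$ then produces a factor that does not depend on the other spins, so $F$ does not depend on this last coupling.
Writing $J^{v,x}$ for the result of setting all the couplings at $v$ and at $x$ to $0$, we conclude that $\chi_U \cdot (F(J^v) - F(J^{v,x}))$ is recoverable from $U$ at cost $8(d-1)M_0$.
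The same holds with $v$ and $x$ exchanged.
The lemma follows by subtracting, and increasing $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cell}}
\label{ss:proof of cell}
In this subsection the constants may also depend on $\delta$, and $D$ is assumed to be large.

Let $C_1$ be the constant in part~3 of Lemma~\ref{l:evaluation}, and let $c_1$ be the constant in part~4 of Lemma~\ref{l:local}.
Put $\theta \coloneqq D^{-C_1-1}$, and call a vertex \emph{weak} if all its couplings are in $[-\theta,\theta]$.
The probability $\varrho$ that a given vertex is weak is at least $(c\theta)^{2d}$.
Put
\[
N \coloneqq \left\lceil \frac{\log(2/\delta)}{c_1 \varrho} \right\rceil
\quad \text{and} \quad
R \coloneqq 3N .
\]
Then $R \le D^C$ and $N \varrho \le C$.
Choose vertices $v_1, \dots, v_N$ such that the cubes $v_i + \Lambda_1$ are pairwise disjoint and contained in $Q_z$.
Let $\chi_z$ be the indicator of the event that $|J_e| \le T$ for all $e$ in $\hE(z)$, and that at least one $v_i$ is weak.
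Write $\chi_z = \sum_{i=1}^N \chi^i$, where $\chi^i$ requires in addition that $v_i$ be the first weak vertex in the list.

\partn{1}
Apply part~4 of Lemma~\ref{l:local} to the cubes $v_i + \Lambda_1$ one after another, and part~3 to each edge of $\hE(z)$.
This gives
\[
\E_{\hE(z)} [(1-\chi_z)F^2]
\le
\left( (1 - c_1\varrho)^N + C R^d e^{-T^2/4} \right) \E_{\hE(z)} F^2 .
\]
The first term in parentheses is at most $\delta/2$.
So is the second, since $R \le D^C$ and $T = \log D$.
This proves part~1 of the theorem.

\partn{2}
Next, we replace a weak vertex by a vacant one.
Let $U_i$ be the set of edges at $v_i$.
Let $p^i$ be the identity on $[-\theta,\theta]^{U_i}$, extended by $0$, and put
\[
S \coloneqq \sum_{i=1}^N \chi^i \cdot (\ell_{p^i} - \ell_0),
\]
where the operators $\ell$ in the $i$-th term act on $U_i$.
The functions $\chi^i$ have disjoint supports.
So by part~3 of Lemma~\ref{l:evaluation}, for every $\psi$ in $\cH$ we have
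\[
\|S\psi\|^2
\le
\sum_{i=1}^N \theta^2 D^{2C_1} \, \E \left[ \one_{v_i \text{ weak}} \, \E_{U_i} \psi^2 \right]
=
N \varrho D^{-2} \|\psi\|^2 .
\]
The equality holds because $\E_{U_i}\psi^2$ does not depend on $J_{U_i}$.
Thus $\|S\| \le \delta$.
On the other hand, by part~2 of Lemma~\ref{l:evaluation},
\begin{equation}
\label{e:weak to vacant}
\Bigl\| SF - \sum_{i=1}^N \chi^i \cdot (F - F^{v_i}) \Bigr\| \le D^C 4^{-D} \|F\| .
\end{equation}

\partn{3}
Any two vertices $v$ and $w$ of $Q_z$ are joined in $Q_z$ by a path of at most $dR$ steps.
By Lemma~\ref{l:vacancy}, the function $\chi_z \cdot (F^v - F^w)$ is recoverable from $\hE(z)$ at cost $dRM_0$.
Fix $w$ in $Q_z$.
Since $G_z = G_z \chi_z$, we have
\begin{equation}
\label{e:decomposition}
G_z F
=
G_z \sum_{i=1}^N \chi^i \cdot (F - F^{v_i})
+ G_z \sum_{i=1}^N \chi^i \cdot (F^{v_i} - F^w)
+ G_z F^w .
\end{equation}
The second term on the right is recoverable at cost $NdRM_0$.

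To treat the third term, order $E(z)$, and for each $e$ in $E(z)$ choose an endpoint $v(e)$ in $Q_z$.
The function $F^{v(e)}$ does not depend on $J_e$, so $s_e F^{v(e)} = 0$.
Therefore
\[
G_z F^w
=
\sum_{e \in E(z)} \Bigl( \prod_{e' < e} (1 - s_{e'}) \Bigr) s_e \bigl( \chi_z \cdot (F^w - F^{v(e)}) \bigr),
\]
and this is recoverable at cost $|E(z)| \, dRM_0$.

So the sum of the last two terms of~\eqref{e:decomposition} is recoverable from $\hE(z)$ at cost $D^C M_0$.
Let $A_z'$ be an operator that recovers it, and put
\[
A_z \coloneqq G_z - G_z S - A_z'.
\]
Then $\|G_z - A_z - A_z'\| \le \|S\| \le \delta$.
The bounds on $\|A_z'\|$ and $\|A_z'F'\|$ hold by the choice of $A_z'$.
The bound on $\|A_z F\|$ follows from this choice, together with~\eqref{e:weak to vacant} and~\eqref{e:decomposition}.
\qed

\subsection{Proof of Theorem~\ref{t:orthogonality}}
\label{ss:proof of orthogonality}
By the Cauchy--Schwarz inequality we may assume that $L$ is large, and that $F$ and $F'$ are nonzero.
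From now on we divide them by their norms, which does not affect Lemma~\ref{l:gauge} or the conclusions of Theorem~\ref{t:cell}.
Let $\delta$ in $(0,1/8)$ be a small constant, depending only on $d$, to be chosen in parts~2 and~3 below.
Put
\[
D \coloneqq \left\lceil \exp\left( c_2 \sqrt{\log L} \right) \right\rceil ,
\]
let $R$ and $M$ be given by Theorem~\ref{t:cell}, and put $m \coloneqq \lfloor L/R \rfloor - 2$.
If $c_2$ is small enough in terms of $\varepsilon$ and of the constant of Theorem~\ref{t:cell}, then
\begin{equation}
\label{e:scales}
m \ge L^{1-\varepsilon/2}
\quad \text{and} \quad
M \le L^{1/2 - 3\varepsilon/4}.
\end{equation}
Theorem~\ref{t:cell} applies to every $z$ with $0 < |z| \le m$.

\partn{1}
Write $|J|$ for $(|J_e|)_{e \in E_L}$.
Define a probability measure $\bQ$ on pairs $(X,|J|)$, where $X$ is a subset of $E_L$, by
\[
\bQ(X = X_0, \, |J| \in \mathcal{B}) \coloneqq \E \left[ \one_{\mathcal{B}}(|J|) \, (s_{X_0}F)^2 \right].
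\]
Summing over $X_0$, we see that $|J|$ has the same law under $\bQ$ as under $F^2 \dd \bP$.
Say that $z$ is \emph{good} if $\chi_z = 1$, and \emph{touched} if $X$ meets $E(z)$.
The projections $G_z$ commute, and $\bQ$ is their joint spectral measure for $F$, with $G_z$ corresponding to the event that $z$ is good and touched.

A \emph{route} is a self-avoiding nearest-neighbor path $(0,z_1,\dots,z_m)$ in $\Z^d$.
There are at most $(2d)^m$ routes.
By Lemma~\ref{l:gauge}, $\bQ$-almost surely $X$ contains a path from $0$ to a vertex of norm $L$.
Follow the cells that this path visits, erase loops, and keep the first $m$ steps.
We obtain a route all of whose points are touched.

\partn{2}
Put $m_* \coloneqq \lceil m/5^d \rceil$.
For each route $\pi$, fix a set $\pi_*$ of $m_*$ of the points $z_1, \dots, z_m$ with mutual distances at least $3$.
The sets $\hE(z)$ with $z$ in $\pi_*$ are pairwise disjoint.
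Applying part~1 of Theorem~\ref{t:cell} repeatedly, we see that for any $k$ given points of $\pi_*$, the $\bQ$-probability that none of them is good is at most $\delta^k$.
So the $\bQ$-probability that, for some route $\pi$, fewer than $m_*/2$ points of $\pi_*$ are good is at most
\[
(2d)^m \, 2^m \, \delta^{m_*/2}.
\]
We choose $\delta$ so that this is at most $e^{-m}$.

\partn{3}
The operators of adjacent cells need not commute, so we select a sparse family of cells.
Mark each point of $\Z^d$ independently with probability $1/2$.
Let $\cZ$ be the set of marked points $z$ with $0 < |z| \le m$ that have no other marked point in $z + \Lambda_1$.
The sets $\hE(z)$ with $z$ in $\cZ$ are pairwise disjoint.
For each route $\pi$, the points of $\pi_*$ belong to $\cZ$ independently, with probability $\vartheta \coloneqq 2^{-3^d}$.

Put $n \coloneqq \lfloor \vartheta m_*/4 \rfloor$, and let $\cC$ be the collection of subsets of $\cZ$ with $n$ elements that are contained in some route.
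Then $|\cC| \le (4d)^m$, and $n \ge \vartheta m/(8 \cdot 5^d)$.
Reducing $\delta$ if necessary, we have
\begin{equation}
\label{e:entropy}
|\cC| \, (8\delta)^n \le e^{-m}.
\end{equation}

Fix $(X,|J|)$ outside the exceptional event of part~2.
By part~1, there is a route $\pi$ such that at least $m_*/2$ points of $\pi_*$ are good and touched.
By the Chernoff bound, with probability at least $1 - \exp(-\vartheta m_*/16)$ at least $n$ of them are in $\cZ$.
So by Fubini's theorem we can fix $\cZ$ in such a way that, with $\bQ$-probability at least $1 - 2e^{-cm}$, some member of $\cC$ has all its points good and touched.
In terms of the projection $\Pi$ of Lemma~\ref{l:projections}, this says that
\begin{equation}
\label{e:many cells}
\|(1-\Pi)F\|^2 \le 2e^{-cm}.
\end{equation}

\partn{4}
Apply Lemma~\ref{l:projections} to the operators of Theorem~\ref{t:cell}, for $z$ in $\cZ$.
By~\eqref{e:entropy} and~\eqref{e:many cells}, we obtain
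\[
|\E[FF']| \le C L^d M 4^{-D} + C e^{-cm} + \exp(-cm/M^2).
\]
By~\eqref{e:scales} we have $m \ge m/M^2 \ge L^{\varepsilon}$.
Since $D$ grows faster than $\log L$ and slower than every power of $L$, the right-hand side is at most $Ce^{-D}$.
This completes the proof of Theorem~\ref{t:orthogonality}.
\qed

\appendix

\section{Two couplings in series at two temperatures}
\label{s:series}

Let $\beta$, $\beta'$, and $\Delta$ be as in~\S\ref{ss:statements}, and recall that $\omega(a,b) = \tanh(\beta a)\tanh(\beta b)$.
If $\beta'$ is finite, two points $(a,b)$ and $(a',b')$ of $\R^2$ are \emph{$\beta'$-equivalent} if
\[
\tanh(\beta' a)\tanh(\beta' b) = \tanh(\beta' a')\tanh(\beta' b').
\]
If $\beta' = +\infty$, they are \emph{$\beta'$-equivalent} if $a = a'$ and $\min\{b,b'\} \ge |a| + 1$.

\begin{lemm}
\label{l:series}
Let $n \ge 2$ be an integer, and let $\varsigma$ be in $\{-1,1\}$.
There are finitely many real numbers $c_i$, and pairs of $\beta'$-equivalent points $p_i$ and $q_i$ in $[-C\log n, C \log n]^2$, such that $\sum_i |c_i| \le n^C/\Delta$ and such that every polynomial $Q$ of degree at most $n$ satisfies
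\[
Q(\varsigma) - Q(0) = \sum_i c_i \bigl( Q(\omega(p_i)) - Q(\omega(q_i)) \bigr).
\]
\end{lemm}

\begin{proof}
Changing the sign of the first coordinate preserves $\beta'$-equivalence and changes the sign of $\omega$.
So we may assume $\varsigma = 1$.
Put $\rho \coloneqq 1/(4n^2)$ and $I \coloneqq [\rho,1-\rho]$.

\partn{1}
We show that there is $\lambda \ge c\rho\Delta$ with the following property.
For all $u$ in $I$ and $u'$ in $[u,ue^\lambda]$, there are $\beta'$-equivalent points $p$ and $q$ in $[0,C\log n]^2$ with $\omega(q) = u$ and $\omega(p) = u'$.

Let $a_0 > 0$ be such that $q \coloneqq (a_0,a_0+1)$ satisfies $\omega(q) = u$.
Then
\[
\rho \le 1 - u \le 1 - \tanh^2(\beta a_0) \le 4 e^{-2\beta a_0}.
\]
So $e^{2\beta a_0} \le 4/\rho$, and in particular $a_0 + 2 \le C \log n$.
For $b$ in $[a_0+1,a_0+2]$, let $a = a(b)$ in $(0,a_0]$ be such that $(a,b)$ is $\beta'$-equivalent to $q$.
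For $s > 0$, put $\Gamma(s) \coloneqq \sinh(2sb)/\sinh(2sa)$, and put $\Gamma(+\infty) \coloneqq +\infty$.
The derivative of $t \mapsto \log\tanh(st)$ is $2s/\sinh(2st)$.
Hence $\mathrm{d}a/\mathrm{d}b = -1/\Gamma(\beta')$, and
\begin{equation}
\label{e:transversality}
\frac{\mathrm{d}}{\mathrm{d}b} \log \omega(a(b),b)
=
\frac{2\beta}{\sinh(2\beta b)} \left( 1 - \frac{\Gamma(\beta)}{\Gamma(\beta')} \right).
\end{equation}
The first factor is at least $c\rho$.
The second equals $1$ if $\beta' = +\infty$.
To estimate it otherwise, note that $\eta(t) \coloneqq t \coth t$ is increasing and convex on $[0,+\infty)$, with $\eta(0) = 1$.
Since $b - a \ge 1$, for $s$ in $[\beta_0,\beta_1]$ we have
\[
\frac{\mathrm{d}}{\mathrm{d}s} \log \Gamma(s)
=
\frac{\eta(2sb) - \eta(2sa)}{s}
\ge
\frac{\eta(2s) - 1}{s}
\ge c .
\]
So the second factor in~\eqref{e:transversality} is at least $c\Delta$.
The assertion follows from the intermediate value theorem.

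\partn{2}
By Markov's inequality, $\max_{[0,1]}|Q'| \le 2n^2 \max_{[0,1]}|Q|$.
Every point of $[0,1]$ is within $\rho$ of $I$, so $\max_{[0,1]}|Q| \le 2 \max_I |Q|$, and
\[
|Q(1) - Q(0)| \le 4 \max_I |Q| .
\]
The polynomials of degree at most $n$ form a finite-dimensional space.
By the separation theorem, the functional $Q \mapsto Q(1) - Q(0)$ is therefore in the convex hull of the compact set of functionals $Q \mapsto \pm 4 Q(u)$, with $u$ in $I$.
That is, there are finitely many $u_k$ in $I$, and real numbers $w_k$ with $\sum_k |w_k| \le 4$, such that $Q(1) - Q(0) = \sum_k w_k Q(u_k)$.
Taking $Q = 1$ gives $\sum_k w_k = 0$, so
\[
Q(1) - Q(0) = \sum_k w_k \bigl( Q(u_k) - Q(\rho) \bigr).
\]
Each $u_k$ is reached from $\rho$ in at most $1 + \lambda^{-1}\log(1/\rho) \le n^C/\Delta$ steps of the type in part~1.
Writing $Q(u_k) - Q(\rho)$ as a telescoping sum over these steps proves the lemma.
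\end{proof}

\section{Products of projections}
\label{s:projections}

In this appendix $(\cdot,\cdot)$ is the inner product of $\cH$.

\begin{lemm}
\label{l:projections}
Let $M \ge 1$ and $0 < \delta \le 1/8$, and let $\cZ$ be a finite set.
For each $z$ in $\cZ$, let $G_z$ be an orthogonal projection and let $A_z$ and $A_z'$ be operators, all three acting on a set $U_z$, such that
\[
\|G_z - A_z - A_z'\| \le \delta
\quad \text{and} \quad
\|A_z'\| \le M .
\]
Suppose that the sets $U_z$ are pairwise disjoint.
Let $\cC$ be a collection of subsets of $\cZ$, each with $n$ elements, and put
\[
G_\gamma \coloneqq \prod_{z \in \gamma} G_z
\quad \text{and} \quad
\Pi \coloneqq 1 - \prod_{\gamma \in \cC} (1 - G_\gamma).
\]
Then for all unit vectors $F$ and $F'$ we have
\begin{multline*}
|(F,F')|
\le
\frac{1}{\delta} \sum_{z \in \cZ} \bigl( \|A_zF\| + \|A_z'F'\| \bigr)
+ \|(1-\Pi)F\|
\\
+ \bigl( |\cC| (8\delta)^n \bigr)^{1/2}
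+ \exp\left( - \frac{\delta^2 n}{4M^2} \right).
\end{multline*}
\end{lemm}

\begin{proof}
All the operators with index $z$ defined below act on $U_z$.
So operators with different indices commute.

\partn{1}
Let $P_z$ and $P_z'$ be the spectral projections of $A_z^*A_z$ and of $(A_z')^*A_z'$ for the interval $[0,\delta^2]$.
Put $P \coloneqq \prod_z P_z$ and $P' \coloneqq \prod_z P_z'$.
Then
\[
\|F - PF\| \le \sum_z \|(1-P_z)F\| \le \frac{1}{\delta} \sum_z \|A_zF\| ,
\]
and similarly for $F'$.
Since
\[
|(F,F')| \le \|F - PF\| + \|F' - P'F'\| + \|P'PF\| ,
\]
it remains to bound $\|P'PF\|$.

\partn{2}
Put $T_z \coloneqq P_zP_z'P_z$.
Then $0 \le T_z \le 1$, and $\|P'PF\|^2 = (F,\prod_z T_z F)$.
Let $\Theta_z$ be the spectral projection of $T_z$ for the interval $(1 - \delta^2/M^2,1]$.
Let $Y$ be the spectral projection of $\sum_z (1-\Theta_z)$ for the interval $[0,n/2]$.
It commutes with $\prod_z T_z$, and on the range of $1-Y$ this product is at most $(1-\delta^2/M^2)^{n/2}$.
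Therefore
\[
\|P'PF\|
\le
\|YF\| + \exp\left( - \frac{\delta^2 n}{4M^2} \right),
\]
and we have $\|YF\| \le \|Y\Pi\| + \|(1-\Pi)F\|$.

\partn{3}
To bound $\|Y\Pi\|$, let $\psi$ be a unit vector in the range of $\Theta_z$.
Then $P_z\psi = \psi$, so $\|A_z\psi\| \le \delta$, and
\[
\|(1-P_z')\psi\|^2 = 1 - (\psi,T_z\psi) \le \delta^2/M^2 .
\]
It follows that $\|A_z'\psi\| \le \|A_z'P_z'\psi\| + M\|(1-P_z')\psi\| \le 2\delta$.
Hence $\|G_z\Theta_z\| \le 4\delta$.

For each $\gamma$ in $\cC$, the definition of $Y$ implies
\[
Y \le \sum_{\gamma' \subset \gamma, \ |\gamma'| \ge n/2} \ \prod_{z \in \gamma'} \Theta_z .
\]
So $\|G_\gamma Y G_\gamma\| \le 2^n (4\delta)^n$.
Finally, $\Pi \le \sum_{\gamma \in \cC} G_\gamma$, and thus
\[
\|Y\Pi\|^2 = \|Y\Pi Y\| \le \sum_{\gamma \in \cC} \|YG_\gamma Y\| = \sum_{\gamma \in \cC} \|G_\gamma Y G_\gamma\| \le |\cC| (8\delta)^n .
\]
Together with parts~1 and~2, this proves the lemma.
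\end{proof}

\end{document}
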